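\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{conjecture}[proposition]{Conjecture}
\newtheorem{thmA}{Theorem}
\theoremstyle{remark}
\newtheorem*{remarkintro}{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\covol}{covol}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Y}{\mathcal Y}
\newcommand{\En}{\mathcal E}
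\newcommand{\Ram}{\mathcal S}
\newcommand{\Om}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\Nm}{\mathrm N}

\begin{document}

\title{On rational points of Atkin--Lehner quotients of large level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Elkies conjectured that for $N$ large the only points of $X_0^*(N)$ over a given number field are cusps and CM points. We prove that any other point of large level produces an algebraic number of small degree that violates the $abc$ inequality by a fixed proportion. Hence the $abc$ conjecture in bounded degree implies Elkies' statement for the curves $X_0^+(N)$. It implies the whole conjecture if its constant grows polynomially with the degree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a number field. An elliptic curve over $\Qb$ is a \emph{$K$-curve} if it is isogenous to all of its conjugates over $K$. Write $m\,\|\,N$ when $m$ divides $N$ and is prime to $N/m$. The Atkin--Lehner involutions $w_m$ of $X_0(N)$, for $m\,\|\,N$, form a group $W$ of order $2^{\omega(N)}$, where $\omega(N)$ is the number of primes dividing $N$. Set
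\[
X_0^*(N)=X_0(N)/W,\qquad X_0^+(N)=X_0(N)/w_N .
\]
Elkies (in \cite{ElkiesK}) proved that every $K$-curve without complex multiplication comes, up to isogeny, from a point of $X_0^*(N)(K)$ with $N$ squarefree. A point on any of these curves is called \emph{exceptional} if it is neither a cusp nor a CM point. Such points exist in genus greater than one: for instance $X_0^+(137)$ and $X_0^+(311)$ have rational ones (see \cite{Galbraith}). They are expected to disappear as the level grows.

\begin{conjecture}[Elkies]\label{conj:elkies}
If $N$ is large enough in terms of $K$, then $X_0^*(N)(K)$ has no exceptional points.
\end{conjecture}

For $K=\Q$, the levels $p^r$ with $r\ge2$ were treated by Bilu, Parent and Rebolledo (\cite{BP}, \cite{BPR}). Hashimoto, Keller and Le Fourn \cite{HKL} proved integrality results for general non-squarefree levels. These works need a quotient of the Jacobian of rank zero. For squarefree $N$ no such quotient is expected, since all signs of functional equations are $-1$. Many individual levels have been handled by quadratic Chabauty, but the conjecture remains open even for $X_0^+(p)(\Q)$ with $p$ prime (see \cite{ADK} and \cite{AHS}).

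We relate the problem to the $abc$ conjecture. Let $h$ be the absolute logarithmic Weil height. For a number field $F$ and $\lambda\in F\setminus\{0,1\}$ put
\[
\delta(F)=\frac{\log|\disc F|}{[F:\Q]},\qquad
\cond_F(\lambda)=\frac1{[F:\Q]}\sum_{\p}\log \Nm\p ,
\]
where $\p$ runs over the primes of $F$ at which $\lambda$ reduces to $0$, $1$ or $\infty$. The following is Vojta's conjecture \cite{Vojta} for $\PP^1\setminus\{0,1,\infty\}$.

\begin{conjecture}[$abc$ in bounded degree]\label{conj:abc}
For all $\varepsilon>0$ and $D\ge1$ there is a constant $B(\varepsilon,D)$ such that
\[
h(\lambda)\le(1+\varepsilon)\bigl(\delta(F)+\cond_F(\lambda)\bigr)+B(\varepsilon,D)
\]
whenever $[F:\Q]\le D$ and $\lambda\in F\setminus\{0,1\}$.
\end{conjecture}

Call $N$ \emph{admissible} if at most one prime divides it more than once. Conjecture~\ref{conj:elkies} reduces to admissible levels (see \S\ref{section:proofs}). Our main result is unconditional.

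\begin{thmA}\label{thm:main}
There are effectively computable constants $\kappa>0$ and $N_0$, depending only on $K$, with the following property. Let $N\ge N_0$ be admissible and let $x\in X_0^*(N)(K)$ be exceptional. Then there exist a point $P_0\in X_0(N)(\Qb)$ above $x$, an extension $F/\Q(P_0)$ of degree at most $6$, and a Legendre parameter $\lambda\in F$ of the elliptic curve of $P_0$, such that
\[
h(\lambda)\ge N^{1/3}\qquad\text{and}\qquad
\delta(F)+\cond_F(\lambda)\le(1-\kappa)\,h(\lambda).
\]
\end{thmA}

It has two consequences.

\begin{thmA}\label{thm:plus}
Assume Conjecture~\ref{conj:abc}. For $N$ large in terms of $K$ and $D$, no exceptional point of $X_0^*(N)(K)$ lifts to a point of $X_0(N)$ of degree at most $D$. In particular, for $N$ large in terms of $K$, the set $X_0^+(N)(K)$ consists of cusps and CM points.
\end{thmA}

\begin{thmA}\label{thm:star}
Assume that Conjecture~\ref{conj:abc} holds with $B(\varepsilon,D)=(2D)^{A(\varepsilon)}$ for some function $A$. Then Conjecture~\ref{conj:elkies} holds for every number field $K$.
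\end{thmA}

\begin{remarkintro}
We do not prove Elkies' conjecture unconditionally. A proof of Vojta's inequality for points of bounded degree has recently been announced (see the accounts in \cite{Curvature} and \cite{Tensor}). Granting that announcement, Theorem~\ref{thm:plus} settles the problem for $X_0^+(N)$, including prime levels. We have not checked the announced proof, so we keep it as a hypothesis. Theorem~\ref{thm:star} asks for more, because a point of $X_0^*(N)(K)$ may lift only to an extension of degree $2^{\omega(N)}$. Its hypothesis is implied by the uniform $abc$ conjecture of \cite{GS}, in which $B$ does not depend on $D$.
\end{remarkintro}

Here is the idea of the proof. The field of definition of $P_0$ varies, and its discriminant could a priori be large enough to make the $abc$ inequality harmless. If so, the fibre $Z$ above $x$ has small self-intersection on an arithmetic surface. On the other hand, inertia acts on $Z$ through $W$. So at a ramified prime, $Z$ meets the divisor $R$ of fixed points of $W$, which consists of about $\sqrt N$ CM points. The Hodge index theorem then bounds the height by $N^{1/2+o(1)}$, while isogeny estimates bound it below by $N^{1/2-o(1)}$. Most of the work goes into removing both factors $N^{o(1)}$. We do this by applying a suitable combination of Hecke operators to $Z$ and $R$, and by using all archimedean places in the period theorem.

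Several ingredients are borrowed. Opposing a height bound to an isogeny estimate is the strategy of \cite{BP}. Applying $abc$ along a three-point cover goes back to \cite{ElkiesABC}. Our use of the Hodge index theorem is a form of Mumford's gap principle \cite{Mumford}, with Green functions supported on discs as in \cite{Bost}; see \cite{Parent} for earlier height bounds on $X_0(p)$ by Arakelov theory. The estimates for CM points follow the lines of \cite{GS}, and the weights of the Hecke operators are modelled on Soundararajan's resonator \cite{Sound}.

The plan of the article is the following. In \S\ref{section:heights} we introduce the modular curve we work on and bound the height of an exceptional point from below. Section~\ref{section:hodge} contains the inequality coming from the Hodge index theorem. In \S\ref{section:CM} we relate ramified primes to CM points, and in \S\ref{section:amplifier} we choose the Hecke operators. The three theorems are proved in \S\ref{section:proofs}.

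Two questions are left open.
\begin{itemize}
\item Can $1-\kappa$ be replaced by $o(1)$ in Theorem~\ref{thm:main}?
\item Can the growth condition in Theorem~\ref{thm:star} be dropped?
\end{itemize}

\section{The height of an exceptional point}\label{section:heights}

After enlarging $K$ we assume that it is Galois over $\Q$. Until the end of the proof of Theorem~\ref{thm:main}, the level $N$ is admissible and large, and $x\in X_0^*(N)(K)$ is exceptional. Implied constants are effective and depend only on $K$. The symbol $o(1)$ refers to $N\to\infty$ and is effective and uniform in $x$. We put
\[
\psi(a)=a\prod_{\ell\mid a}\Bigl(1+\frac1\ell\Bigr),\qquad \Pi=\frac{\psi(N)}N,\qquad M=N^{1/10}.
\]

\subsection{The Legendre cover}
Let $E_\lambda$ be the Legendre curve $v^2=u(u-1)(u-\lambda)$. Let $\Y^\circ$ be the finite \'etale cover of $\Spec\Z[\frac1{2N}][\lambda,\frac1{\lambda(1-\lambda)}]$ classifying cyclic subgroups $C\subset E_\lambda$ of order $N$, where we require $(0,0)\in C$ if $N$ is even. Its generic fibre $Y$ is the geometrically connected modular curve of level $\Gamma(2)\cap\Gamma_0(N)$. Its degree $\mu$ over the $\lambda$-line is at least $N/3$.

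A geometric point of $\Y^\circ$ is an isomorphism class of triples $P=(E,\beta,C)$, with $\beta$ an ordered basis of $E[2]$. Forgetting $\beta$ gives a surjection $Y\to Y_0(N)$ of degree at most $6$. Recall that
\[
w_m(E,C)=\bigl(E/C[m],\,(E[m]+C)/C[m]\bigr).
\]
For $P\in Y(\Qb)$ we write $h(P)$, $\delta(P)$ and $\cond(P)$ for $h(\lambda(P))$, $\delta(\Q(P))$ and $\cond_{\Q(P)}(\lambda(P))$.

We have $h(j(E))=6h(P)+O(1)$. The stable Faltings height $h_F$ satisfies $|h(j(E))-12h_F(E)|\ll\log(2+h(j(E)))$ (see \cite{Silverman}), and changes by at most $\frac12\log n$ under an isogeny of degree $n$. Therefore
\begin{equation}\label{eq:isog-height}
|h(P)-h(P')|\ll\log N+\log(1+h(P))
\end{equation}
if the curves of $P$ and $P'$ are linked by an isogeny of degree at most $N^2$.

If $A\subset E$ is cyclic of order $a$ prime to $2N$, let $P/A$ be the curve $E/A$ with the images of $\beta$ and $C$. We identify divisors on $Y(\Qb)$ with finitely supported functions and put
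\[
(T_aD)(P)=\sum_{A}D(P/A),
\]
where the sum is over the $\psi(a)$ cyclic subgroups of order $a$. Every triple has automorphism group $\{\pm1\}$, so passing to dual isogenies shows that $T_a$ is symmetric. In other words $T_a[P]=\sum_A[P/A]$. The usual relations hold: $T_aT_b=T_{ab}$ for coprime $a,b$, and $T_\ell^2=T_{\ell^2}+\ell+1$ for $\ell$ prime.

\begin{definition}
Let $Z\subset Y(\Qb)$ be the set of points lying above $x$ or one of its conjugates over $\Q$. Let $z=\#Z$, and let $H$ be the height of one fixed point of $Z$.
\end{definition}

The group $W$ acts freely on exceptional points of $X_0(N)$, so $2^{\omega(N)}\le z\ll2^{\omega(N)}=N^{o(1)}$.

\begin{lemma}\label{lemma:distinct}
Let $P,P'\in Z$ have the same image in $X_0^*(N)$, and let $A,A'$ be cyclic subgroups of order prime to $2N$. If $P/A=P'/A'$, then $P=P'$ and $A=A'$. Moreover $\delta(P/A)\ge\delta(P)-\delta(K)$.
\end{lemma}

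\begin{proof}
The curve $E'$ of $P'$ is $E/C[m]$ for some $m\,\|\,N$. Since $E$ has no CM, $m$ divides the degree of every isogeny $E\to E'$. The isogeny through $E/A$ has degree prime to $N$, so $m=1$ and $E'=E$. The two quotient maps are cyclic, so both generate $\Hom(E,E/A)$ and they agree up to sign. They are injective on $E[2N]$, and the first claim follows.

Applied to $P'=\sigma P$ with $\sigma\in\Gal(\Qb/K)$, this gives $\Q(P)\subset K(P/A)$. The function $\delta$ is increasing in towers and subadditive on composita. Hence $\delta(P)\le\delta(P/A)+\delta(K)$.
\end{proof}

\subsection{A lower bound}
We use the period theorem in the following form.

\begin{theorem}[Gaudron--R\'emond]\label{thm:periods}
Let $(X,L)$ be a polarized abelian surface over a number field $F$. For $\sigma:F\hookrightarrow\CC$, let $\rho_\sigma$ be the least norm, for the Riemann form of $L$, of a period of $X_\sigma$ that is not a period of a proper abelian subvariety. Then
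\[
\frac1{[F:\Q]}\sum_\sigma\frac{(\deg_LX)^{1/2}}{\rho_\sigma^2}\le 50\cdot2^{10}\max\bigl(1,h_F(X),\log\deg_LX\bigr).
\]
\end{theorem}

\begin{proof}
See \cite[Th\'eor\`eme 1.2]{GR}.
\end{proof}

\begin{proposition}\label{prop:lower}
We have $zH\gg\Pi\sqrt N$. In particular $H\ge N^{1/2-o(1)}$.
\end{proposition}

\begin{proof}
Let $P=(E,\beta,C)$ be the fixed point of $Z$ and put $F=K(P)$. Let $\phi:E\to E'=E/C$ be the quotient map, defined over $F$. The group $\Gal(\Qb/K)$ acts on the point $(E,C)$ of $X_0(N)$ through a homomorphism to $W$. If $G$ is its image, then $[F:\Q]\ll\#G$.

Fix an embedding $\sigma_0:F\hookrightarrow\CC$. Write $E=\CC/\Lambda$ and $E'=\CC/\Lambda'$, with $\phi$ induced by the identity and
\[
\Lambda=\Z\omega_1+\Z\omega_2,\qquad\Lambda'=\Z\omega_1+\Z\frac{\omega_2}N .
\]
Let $\gamma_i=a_i\omega_1+b_i\omega_2/N$, for $i=1,2$, be a reduced basis of $\Lambda'$. Thus $|\gamma_1|\le|\gamma_2|$ and $\covol\Lambda'\gg|\gamma_1\gamma_2|$. Put $k=\lfloor|\gamma_2/\gamma_1|^2\rfloor$. On $X=E\times E'$ consider
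\[
f_i:X\to E',\quad f_i(u,v)=a_i\phi(u)+b_iv,\qquad L=k\,f_1^*(0)+f_2^*(0).
\]
The map $(f_1,f_2)$ is an isogeny of degree $N$. So $L$ is a polarization over $F$ with $\deg_LX=2kN$.

Every elliptic curve in $X$ lies in the kernel of a map $a\phi(u)+bv$ with $(a,b)\in\Z^2\setminus\{0\}$. Hence $\omega=(\omega_1,\omega_2/N)$ is not a period of a proper abelian subvariety. Its squared norm is
\[
\frac{k|\gamma_1|^2+|\gamma_2|^2}{\covol\Lambda'}\ll\sqrt k .
\]
For each $w_m\in G$ there is an embedding $\sigma$ at which $\phi$ becomes the natural map $\CC/\Lambda_m\to\CC/\Lambda'_m$, where
\[
\Lambda_m=\Z\omega_1+\Z\frac{\omega_2}m,\qquad\Lambda'_m=\Z\frac{\omega_1}m+\Z\frac{\omega_2}N .
\]
These embeddings are distinct. The same vector $\omega$ is a period at each of them, and $\covol\Lambda'_m=\covol\Lambda'/m$. Thus $\rho_\sigma^2\ll m\sqrt k$.

Finally, $\sqrt k\ll1+\log^+|\sigma_0j(E')|\le1+[F:\Q]\,h(j(E'))$. So $h_F(X)$ and $\log\deg_LX$ are at most $O(H+\log N)$, and Theorem~\ref{thm:periods} gives
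\[
\frac{\sqrt N}{\#G}\sum_{w_m\in G}\frac1m\ll H+\log N .
\]
The Fourier coefficients of the function $w_m\mapsto1/m$ on $W$ are the positive numbers $\prod_{q^e\|N}(1\pm q^{-e})$, up to normalization. By Poisson summation, its mean over $G$ is at least its mean over $W$. The latter is $2^{-\omega(N)}\prod_{q^e\|N}(1+q^{-e})\gg\Pi/z$, because $N$ is admissible. Hence $z(H+\log N)\gg\Pi\sqrt N$. The term $z\log N=N^{o(1)}$ is negligible.
\end{proof}

Together with \eqref{eq:isog-height}, this gives
\begin{equation}\label{eq:same-height}
h(P/A)=(1+o(1))H\qquad\text{for }P\in Z\text{ and }\#A\le M .
\end{equation}

\begin{lemma}\label{lemma:cusps}
For $P\in Z$ we have $\cond(P)\le N^{-1/2+o(1)}H$.
\end{lemma}

\begin{proof}
Let $\p$ be an odd prime of $F=\Q(P)$ at which $\lambda$ reduces to $0$, $1$ or $\infty$. Then $E$ is a twist of a Tate curve at $\p$. For $d\mid N$, let $n_d$ be the order of the pole of $j(E/C[d])\in F$ at $\p$, a positive integer. Choose $d$ so that $C[d]$ is the intersection of $C$ with the roots of unity of the Tate curve. Then $n_d=dn_1=(N/d)n_N$, so $n_d\ge\sqrt N$. It follows that
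\[
\cond(P)\le\log2+N^{-1/2}\sum_{d\mid N}h\bigl(j(E/C[d])\bigr).
\]
We conclude by \eqref{eq:isog-height}, the divisor bound and Proposition~\ref{prop:lower}.
\end{proof}

\section{The Hodge index inequality}\label{section:hodge}

In this section a \emph{divisor} is a finitely supported function $D:Y(\Qb)\to\mathbb R_{\ge0}$ invariant under $\Gal(\Qb/\Q)$. It defines a horizontal divisor with real coefficients on the regular scheme $\Y^\circ$. For divisors $D,D'$ with disjoint supports, let $I(D,D')$ be the sum of their intersection multiplicities at the closed points of $\Y^\circ$, each weighted by the logarithm of the size of the residue field. Put
\[
\deg D=\sum_PD(P),\qquad h^+(D)=\sum_PD(P)\,(h(P)+1).
\]

\begin{proposition}\label{prop:hodge}
There is an absolute constant $C_0$ such that the quantity
\[
\En(D)=\sum_PD(P)^2\bigl(h(P)-\delta(P)+C_0\log N\bigr)+\frac{2\deg D\cdot h^+(D)}\mu
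\]
is non-negative for every divisor $D$, and such that for $D,D'$ with disjoint supports
\[
I(D,D')\le\sqrt{\En(D)\En(D')}+\frac{2h^+(D)h^+(D')}\mu .
\]
\end{proposition}

We first construct a model. Let $\Y_0$ be the normalization of $\PP^1_\Z$ in the function field of $Y$. Let $\Y$ be its minimal desingularization and $\pi:\Y\to\PP^1_\Z$ the natural map. The scheme $\Y^\circ$ is open in $\Y$. Let $\mathcal K$ be the divisor of $d\lambda$, seen as a rational section of $\omega_{\Y/\Z}$.

\begin{lemma}\label{lemma:canonical}
There is a positive integer $n\le2N^9$ such that $\mathcal K\le\dv\bigl(n\lambda(1-\lambda)\bigr)+\pi^*(\infty)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the group of the Galois closure of $\Q(Y)/\Q(\lambda)$. It is a subquotient of $\mathrm{GL}_2(\Z/N)$. Take $n=\prod_{p\mid2N}p^{1+2v_p(\#\Gamma)}$.

In codimension one on $\Y_0$, the divisor $\mathcal K$ is $-2\pi^*(\infty)$ plus the different of $\pi$. The horizontal part of the different is at most the pull-back of $(0)+(1)+(\infty)$. The vertical part lies over the primes $p\mid2N$, and we claim that it is at most $\dv(n)$.

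Complete the Galois closure at a vertical component and normalize $v(p)=1$. The maximal tame subextension has different of valuation less than $1$. It is followed by at most $v_p(\#\Gamma)$ cyclic steps of degree $p$. In each step the valuation ring is generated by one element $t$, either a uniformizer or a lift of a generator of the residue extension. In both cases $v(\sum_{i<p}c_it^i)=\min v(c_it^i)$ for $c_i$ in the smaller field. So the derivative at $t$ of the minimal polynomial has valuation at most $v(pt^{p-1})\le2$. This proves the claim.

Thus $\dv(n\lambda(1-\lambda))+\pi^*(\infty)-\mathcal K$ has effective push-forward to $\Y_0$. By minimality $\mathcal K$ has non-negative degree on every exceptional curve, so this difference has non-positive degree on them. The intersection form on the exceptional curves is negative definite, and therefore the difference is effective.
\end{proof}

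Fix a smooth convex function $\varphi$ with $\varphi(t)=0$ for $t\le\frac12$ and $\varphi(t)=t-1$ for $t\ge2$. For $P\in Y(\CC)$ put $r_P=\min(|\lambda(P)|,|1-\lambda(P)|)$. The disc $|\lambda-\lambda(P)|<r_P$ lifts isomorphically to a neighbourhood of $P$. Define
\[
g_P=\varphi\Bigl(\log\frac{r_P}{|\lambda-\lambda(P)|}\Bigr)
\]
on that neighbourhood and $g_P=0$ elsewhere. This is a non-negative Green function for $P$, and its curvature form is non-negative because $\varphi$ is convex. For a divisor $D$, let $\widehat D$ be its closure in $\Y$ with the Green function $g_D=-\log\|1_D\|=\sum D(P)g_P$. Since Green functions and curvature forms are non-negative,
\begin{equation}\label{eq:positive}
\widehat D\cdot\widehat{D'}\ge I(D,D')\ge0\qquad\text{if the supports are disjoint.}
\end{equation}

\begin{lemma}\label{lemma:self}
Every divisor $D$ satisfies $-\widehat D^2\le\sum_PD(P)^2(h(P)-\delta(P)+C_0\log N)$, for an absolute constant $C_0$.
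\end{lemma}

\begin{proof}
By \eqref{eq:positive} we may assume that $D$ is the Galois orbit of one point $P$. Its closure is $\Spec\Om$ for an order $\Om$ of $F=\Q(P)$. The number $\widehat D^2$ is the arithmetic degree of $\Om_\Y(D)|_D$ plus the integral of $g_D$ against its curvature form, which is non-negative.

By adjunction, $\omega_{\Y/\Z}(D)|_D$ is the dualizing module of $\Om$. For the trivial metric, its degree is $\log|\disc\Om|\ge\log|\disc F|$. The metric induced on $\omega_{\Y/\Z}|_D$ satisfies $\|d\lambda\|\ge r_{P'}/e$ at each complex point $P'$ of $D$. Hence
\[
-\widehat D^2\le(\mathcal K\cdot D)_{\rm fin}+\sum_{P'\in D}(1-\log r_{P'})-\log|\disc F| .
\]
By Lemma~\ref{lemma:canonical} and the product formula, the first two terms add up to at most
\[
(\pi^*(\infty)\cdot D)_{\rm fin}+\sum_{P'\in D}\Bigl(1+\log n+\log\max\bigl(|\lambda(P')|,|1-\lambda(P')|\bigr)\Bigr).
\]
This is at most $[F:\Q]\,(h(P)+1+\log2n)$.
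\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hodge}]
Let $\xi=\pi^*\Om(1)$ with the Fubini--Study metric. It has degree $\mu$ on the generic fibre, $\xi^2\ge0$, and $\xi\cdot\widehat D\le h^+(D)$.

The arithmetic Hodge index theorem (\cite{Faltings}, \cite{Hriljac}) says that the intersection pairing is negative semidefinite on arithmetic divisors of degree zero on the generic fibre. Apply it to $D^0=\widehat D-\frac{\deg D}\mu\xi$. Lemma~\ref{lemma:self} gives $0\le-(D^0)^2\le\En(D)$. By the Cauchy--Schwarz inequality, $D^0\cdot D'^0\le\sqrt{\En(D)\En(D')}$. On the other hand
\[
\widehat D\cdot\widehat{D'}\le D^0\cdot D'^0+\frac{\deg D\cdot h^+(D')+\deg D'\cdot h^+(D)}\mu .
\]
The result follows from \eqref{eq:positive} and $\deg\le h^+$.
\end{proof}

\section{Ramified primes and CM points}\label{section:CM}

\subsection{The fixed points}
For $m\,\|\,N$ we always write $d=N/m$. For a prime $\ell$, put $r_m(\ell)=1+\left(\frac{-4m}\ell\right)$. For an integer $b\ge1$, put $r_m(b)=\prod_{\ell\mid b}r_m(\ell)$.

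\begin{definition}
For $m\,\|\,N$, let $R_m$ be the set of points $(E,\beta,C)\in Y(\Qb)$ having an endomorphism $\alpha$ with
\[
\alpha^2=-m,\qquad\ker\alpha=C[m],\qquad\alpha C[d]=C[d].
\]
Let $R_0$ be the set of points having an endomorphism $\alpha$ of discriminant $-3$ or $-4$ with $\alpha C\subset C$. In both cases set
\[
q_m=\sum_{Q\in R_m}\bigl(h(Q)+\log N\bigr).
\]
\end{definition}

These are finite Galois stable sets of CM points, so they are disjoint from the Hecke orbit of $Z$.

\begin{lemma}\label{lemma:qm}
We have $q_0\le N^{o(1)}$, and for $m\,\|\,N$
\[
q_m\ll4^{\omega(d)}\,\Pi\sqrt m\prod_{\ell\le N,\ \ell\nmid N}\Bigl(1+\frac{r_m(\ell)}\ell\Bigr).
\]
In particular $\sum_mq_m\le N^{1/2+o(1)}$.
\end{lemma}

\begin{proof}
The $\alpha$-stable cyclic subgroups of order $\ell^e$ are the zeros in $\PP^1(\Z/\ell^e)$ of the quadratic form $\det(v,\alpha v)$, whose discriminant is that of $\alpha$. By Hensel's lemma there are at most two if $\ell$ does not divide this discriminant, and $O(1)$ if $\ell\le3$ and $\ell^3$ does not divide it. So $\#R_0\ll2^{\omega(N)}$, which gives the bound for $q_0$. Likewise each $j$-invariant occurs $O(2^{\omega(d)})$ times in $R_m$.

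Since $\alpha$ has cyclic kernel, a curve in $R_m$ has endomorphism ring of discriminant $\Delta\in\{-4m,-m\}$. Let $n_\Delta$ be the class number. Let $\nu(a)$ be the number of $b$ modulo $2a$ with $b^2\equiv\Delta\pmod{4a}$, and set $S=\sum_{a\le12N^2}\nu(a)/a$.

The singular moduli of discriminant $\Delta$ are conjugate algebraic integers. The one attached to a reduced form $(a,b,c)$ satisfies $\log^+|j|\ll\sqrt{|\Delta|}/a$. So the sum of their heights is $O(\sqrt m\,S)$.

For $X\ge12N$, a reduced form is at most $X$ on the box $|u|\le\sqrt{X/3a}$, $|v|\le\sqrt{X/3c}$. Both bounds are at least $1$, so the box contains $\gg X/\sqrt m$ coprime pairs. The primitive representations of an integer $a'$ by all reduced forms together number at most $6\nu(a')$. Hence $\sum_{a\le X}\nu(a)\gg n_\Delta X/\sqrt m$. Partial summation over $12N\le X\le12N^2$ gives $n_\Delta\log N\ll\sqrt m\,S$.

So the discriminant $\Delta$ contributes $O(2^{\omega(d)}\sqrt m\,S)$ to $q_m$, and it remains to bound $S$. The function $\nu$ is multiplicative. For $e\ge1$ we have $\nu(\ell^e)\le r_m(\ell)$ if $\ell$ is odd and $\ell^2\nmid m$. At the remaining primes, of which there are at most two, $\nu(\ell^e)\ll\ell^{e/2}$. By Mertens' theorem $S\ll\prod_{\ell\le N}(1+r_m(\ell)/\ell)$. The primes dividing $N$ contribute at most $2^{\omega(d)}\Pi$ to this product.
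\end{proof}

\subsection{The action of inertia}
Let $\widetilde Z$ be the disjoint union of the spectra of the rings of integers of the fields $\Q(P)$, one for each Galois orbit in $Z$. Let $\Ram$ be the set of primes $\p$ of $\widetilde Z$ that are ramified over $\Q$ and satisfy the following conditions:
\begin{itemize}
\item the residual characteristic is larger than $M$ and does not divide $2N\disc K$;
\item $\lambda$ does not reduce to $0$, $1$ or $\infty$ at $\p$.
\end{itemize}

\begin{lemma}\label{lemma:inertia}
Let $\p\in\Ram$ be a prime of $\Q(P)$ and extend it to a place of $\Qb$. Then its ramification index is at most $12$, and $P$ has the same reduction as a point of $R_m$, for some $m\,\|\,N$ or for $m=0$.
\end{lemma}

\begin{proof}
The ramification index is the size of the orbit of $P=(E,\beta,C)$ under the inertia group. This group fixes $K$, so it acts on $(E,C)$ through a homomorphism to $W$. As $W$ has exponent two and $\p$ is odd, the image has order at most two. So the orbit has at most $12$ elements.

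Choose $\sigma$ in the inertia group with $\sigma P\neq P$, and let $w_m$ be its image. The points $P$ and $\sigma P$ have the same reduction $(\bar E,\bar\beta,\bar C)$.

If $m=1$, they differ only in $\beta$. So $\bar E$ has an automorphism $\alpha\ne\pm1$ preserving $\bar C$. If $m>1$, the pair $(\bar E,\bar C)$ is fixed by $w_m$. In both cases we obtain $\alpha\in\End(\bar E)\setminus\Z$ with
\[
\ker\alpha=\bar C[m]=\alpha\bar E[m],\qquad\alpha\bar C[d]=\bar C[d].
\]
Let $t$ be the trace of $\alpha$. Then $t\alpha=\alpha^2+m$ kills $\bar E[m]$, so $m\mid t$. Since $t^2<4m$, either $t=0$, or $m\le3$ and $t^2-4m\in\{-3,-4\}$.

By Deuring's theorem \cite[Chapter 13, Theorem 14]{Lang}, the pair $(\bar E,\alpha)$ is the reduction of an elliptic curve over $\Qb$ with an endomorphism. The $2N$-torsion lifts uniquely and compatibly with $\alpha$. This gives a point of $R_m$ if $t=0$, and a point of $R_0$ otherwise.
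\end{proof}

Choose one such $m$ for each $\p\in\Ram$. This partitions $\Ram$ into sets $\Ram_m$, and we put $i_m=\sum_{\p\in\Ram_m}\log\Nm\p$.

\begin{lemma}\label{lemma:disc}
We have $\sum_{P\in Z}\delta(P)\le11\bigl(i_0+\sum_{m\|N}i_m\bigr)+o(zH)$.
\end{lemma}

\begin{proof}
The left hand side is at most $\sum_\p(e_\p-1+v_\p(e_\p))\log\Nm\p$, where the sum is over the primes of $\widetilde Z$ and $e_\p\le z$ is the ramification index. The terms $v_\p(e_\p)$ occur only above primes $p\le z$ and contribute at most $z^2\log z$.

Consider now the terms $e_\p-1$. Primes failing the first condition defining $\Ram$ contribute $O(zM)$. Primes failing the second contribute at most $z\sum_{P\in Z}\cond(P)$. All three quantities are $o(zH)$ by Proposition~\ref{prop:lower} and Lemma~\ref{lemma:cusps}. On $\Ram$ we have $e_\p-1\le11$.
\end{proof}

\subsection{Hecke translates}

\begin{definition}
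An \emph{amplifier} is an operator $T=\sum_ac(a)T_a$, where $a$ runs over the squarefree integers $a\le M$ prime to $2N$, with $c(a)\ge0$ and $\sum_ac(a)^2\psi(a)=1$.
\end{definition}

By the Cauchy--Schwarz inequality, an amplifier satisfies
\begin{equation}\label{eq:degT}
\sum_ac(a)\psi(a)\ll M .
\end{equation}

\begin{proposition}\label{prop:translate}
Let $T$ be an amplifier and let $m\,\|\,N$.
\begin{enumerate}
\item The function $T^2R_m$ takes a constant value $g_m$ on $R_m$, and
\[
g_m\ge\sum_{a,b}c(a)c(ab)\psi(a)r_m(b)\ge1 .
\]
\item $\sum_Q(TR_m)(Q)^2\,(h(Q)+\log N)\ll g_mq_m$.
\item $I(TZ,TR_m)\ge g_mi_m$. Also $I(Z,R_0)\ge i_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $Q\in R_m$, with endomorphism $\alpha$, and let $A$ be cyclic of order $b$ prime to $2N$. The only square roots of $-m$ in $\Q(\alpha)$ are $\pm\alpha$. So $Q/A\in R_m$ if and only if $\alpha A=A$. As $b$ is prime to $4m$, there are exactly $r_m(b)$ such $A$. Thus $T_bR_m$ equals $r_m(b)$ on $R_m$.

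By the Hecke relations, each product $T_aT_{a'}$ is a combination of the operators $T_b$ with non-negative coefficients. This proves that $g_m$ exists. When $a'=ab$, the coefficient of $T_b$ is $\psi(a)$, which gives the first inequality. The terms with $b=1$ give the second.

(2) By the symmetry of $T$, the sum equals
\[
\sum_{Q\in R_m}\ \sum_{a,A}c(a)\,(TR_m)(Q/A)\,\bigl(h(Q/A)+\log N\bigr),
\]
where $A$ is cyclic of order $a$. By \eqref{eq:isog-height}, $h(Q/A)\ll h(Q)+\log N$. Moreover $\sum_{a,A}c(a)(TR_m)(Q/A)=(T^2R_m)(Q)=g_m$.

(3) Fix a prime $p>M$ not dividing $2N$, and compute intersections over the strict henselization of $\Z_p$. There $\widetilde Z$ splits into branches $\Spec V$, with $V$ a strictly henselian discrete valuation ring. A prime $\p$ above $p$ gives $\log\Nm\p/\log p$ branches.

A branch coming from $\Ram_m$ gives a point $P\in\Y^\circ(V)$ with the same reduction as some $Q\in R_m$. Since $p\nmid a$, the cyclic subgroups $A$ of order $a$ are defined over $V$, and reduction matches them with those of $Q$. The branch therefore contributes the cycle $\sum_{a,A}c(a)\,(P/A)_*[\Spec V]$ to $TZ$, and $P/A$ has the same reduction as $Q/A$.

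The prime divisor containing $Q/A$ has coefficient $(TR_m)(Q/A)$ in $TR_m$. Its pull-back along $P/A$ has length at least one. So the branch contributes at least
\[
\sum_{a,A}c(a)(TR_m)(Q/A)\log p=g_m\log p
\]
to $I(TZ,TR_m)$. All other contributions are non-negative, and the first inequality follows. The same argument with $T=1$ proves the second.
\end{proof}

\section{The choice of the amplifier}\label{section:amplifier}

The goal of this section is the following estimate, in which no logarithmic factor may be lost.

\begin{proposition}\label{prop:amplifier}
There is an amplifier for which $\sum_{m\|N}q_m/g_m\ll\Pi\sqrt N$.
\end{proposition}

Put
\[
y=(\log N)^{100},\qquad U=\frac1{20}\sqrt{\frac{\log N}{\log y}} ,
\]
and let $\mathcal P$ be the set of primes $\ell\nmid N$ with $y<\ell\le y^2$. Then $\sum_{\ell\in\mathcal P}1/\ell=\log2+o(1)$.

\begin{lemma}\label{lemma:gain}
There is an amplifier such that, for all $m\,\|\,N$,
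\[
g_m\gg\exp\Bigl(\frac U2\sum_{\ell\in\mathcal P}\frac{r_m(\ell)}\ell\Bigr)\prod_{\ell\le N,\ \ell\nmid N}\Bigl(1+\frac{r_m(\ell)}\ell\Bigr).
\]
\end{lemma}

\begin{proof}
In this proof $\ell$ runs over the primes up to $N^{1/200}$ not dividing $2N$. Put $t(\ell)=U/\ell$ for $\ell\in\mathcal P$ and $t(\ell)=1/\ell$ otherwise. Extend $t$ multiplicatively to squarefree products of these primes, and by zero to other integers. Let $c(a)$ be proportional to $t(a)$ for $a\le M$. Consider
\begin{equation}\label{eq:euler}
\prod_\ell\bigl(1+t(\ell)^2(\ell+1)+t(\ell)r_m(\ell)\bigr)=\sum_{a,b}t(a)t(ab)\psi(a)r_m(b).
\end{equation}
The mean of $\log(ab)$, weighted by the terms of this sum, is at most
\[
\sum_\ell\bigl(t(\ell)^2(\ell+1)+2t(\ell)\bigr)\log\ell
\le\sum_\ell\frac{4\log\ell}\ell+\sum_{\ell\in\mathcal P}\frac{4U^2\log\ell}\ell
\le\Bigl(\frac3{100}+o(1)\Bigr)\log N .
\]
This is less than $\frac12\log M$. By Markov's inequality, the terms with $ab\le M$ make up at least half of \eqref{eq:euler}. Also $\sum_{a\le M}t(a)^2\psi(a)\le\prod_\ell(1+t(\ell)^2(\ell+1))$. So Proposition~\ref{prop:translate}(1) gives
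\[
g_m\ge\frac12\prod_\ell\Bigl(1+\frac{t(\ell)r_m(\ell)}{1+t(\ell)^2(\ell+1)}\Bigr).
\]
For $\ell\in\mathcal P$, both $t(\ell)$ and $t(\ell)^2(\ell+1)$ are $o(1)$, so the factor is at least $\exp(t(\ell)r_m(\ell)/2)$. The other factors equal $(1+r_m(\ell)/\ell)(1+O(\ell^{-2}))$. By Mertens' theorem, the prime $2$, the primes of $\mathcal P$ and the primes between $N^{1/200}$ and $N$ contribute $O(1)$ to the product in the statement.
\end{proof}

Say that $d\,\|\,N$ is \emph{bad} if $\sum_{\ell\in\mathcal P}\left(\frac{-m}\ell\right)\frac1\ell\le-\frac12$, where $m=N/d$. We count bad divisors by Linnik's method, using the large sieve in two forms (see \cite[\S4]{Bombieri}). Let $(a_n)$ be supported in $(X,2X]$, and let $\chi$ run over the primitive characters of conductor $f_\chi\le Q$. Then
\begin{equation}\label{eq:sieve}
\sum_\chi\Bigl|\sum_na_n\chi(n)\Bigr|^2\ll(X+Q^2)\sum_n|a_n|^2 .
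\end{equation}
If $a_n=0$ whenever $n$ has a prime factor at most $Q$, then \eqref{eq:sieve} remains true with the weight $\log(Q/f_\chi)$ inserted on the left (\cite[Th\'eor\`eme 8]{Bombieri}).

\begin{lemma}\label{lemma:bad}
For $1\le D\le N$, the number of bad divisors $d\le D$ is $O(D^{1/8})$.
\end{lemma}

\begin{proof}
For $\ell\in\mathcal P$ we have $\left(\frac{-m}\ell\right)=\left(\frac{-N}\ell\right)\chi_d(\ell)$, where $\chi_d$ is the primitive character attached to $\Q(\sqrt d)$. Its conductor is at most $4D$. As $N$ is admissible, at most two divisors give the same character. So it suffices to bound the number $B$ of primitive characters of conductor at most $4D$ for which
\[
S(\chi)=\sum_{\ell\in\mathcal P}\Bigl(\frac{-N}\ell\Bigr)\frac{\chi(\ell)}\ell
\]
has absolute value at least $\frac12$.

Write $S(\chi)^k=\sum a_n\chi(n)$. The $a_n$ are supported in $(y^k,y^{2k}]$, and satisfy $|a_n|\le k!/n$ and $\sum|a_n|\le1$. Hence $\sum n|a_n|^2\le k!$. We split the range into $O(k\log y)$ dyadic intervals, use the Cauchy--Schwarz inequality, and apply the large sieve to each interval.

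If $4D\le y^{1/4}$, take $k=1$ and use the weighted form with $Q=\sqrt y$. Our characters have weight at least $\frac14\log y$. So $B\log y\ll\log y$, and $B\ll1$.

If $4D>y^{1/4}$, take $Q=4D$ and $k=\lceil2\log Q/\log y\rceil$. Then $y^k\ge Q^2$ and $k\le\log N$, and \eqref{eq:sieve} gives
\[
B\ll4^kk!\,k\log y\ll(4\log N)^k\log N\ll(\log N)^2Q^{1/40}.
\]
Since $(\log N)^2=y^{1/50}\le Q^{2/25}$, we get $B\ll D^{1/8}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:amplifier}]
Take the amplifier of Lemma~\ref{lemma:gain}. By Lemma~\ref{lemma:qm},
\[
\sum_{m\|N}\frac{q_m}{g_m}\ll\Pi\sqrt N\sum_{d\|N}\frac{4^{\omega(d)}}{\sqrt d}\exp\Bigl(-\frac U2\sum_{\ell\in\mathcal P}\frac{r_m(\ell)}\ell\Bigr).
\]
Since $4^{\omega(d)}\ll d^{1/8}$, Lemma~\ref{lemma:bad} shows that the bad divisors contribute $O(1)$ to the last sum.

For the other divisors, $\sum_{\ell\in\mathcal P}r_m(\ell)/\ell\ge\log2-\frac12-o(1)\ge\frac16$. They contribute at most
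\[
\exp\Bigl(4\sum_{\ell\mid N}\ell^{-1/2}-\frac U{12}\Bigr).
\]
Separating the primes up to $\log N$ from the larger ones gives $\sum_{\ell\mid N}\ell^{-1/2}\ll\sqrt{\log N}/\log\log N$. This is $o(U)$, so the contribution is again $O(1)$.
\end{proof}

\section{Proofs of the main results}\label{section:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We look for $P\in Z$ such that $\lambda=\lambda(P)$ and $F=\Q(P)$ satisfy the statement. After conjugation such a point lies above $x$. By Proposition~\ref{prop:lower} and \eqref{eq:same-height}, every $P\in Z$ has $h(P)\ge N^{1/3}$.

Fix $0<\kappa\le\frac1{100}$ and suppose that $\delta(P)+\cond(P)>(1-\kappa)h(P)$ for all $P\in Z$. By Lemmas~\ref{lemma:cusps} and~\ref{lemma:distinct},
\begin{equation}\label{eq:large-disc}
\delta(P/A)\ge(1-\kappa-o(1))H\qquad\text{for }P\in Z\text{ and }\#A\le M .
\end{equation}

We first discard $R_0$. We have $\En(Z)\ll zH$ and $\En(R_0)\le N^{o(1)}$. Propositions~\ref{prop:translate}(3) and~\ref{prop:hodge} give
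\[
i_0\le N^{o(1)}\sqrt{zH}+N^{-1+o(1)}zH=o(zH).
\]
So Lemma~\ref{lemma:disc} and \eqref{eq:large-disc} imply, for $N$ large,
\begin{equation}\label{eq:many}
\sum_{m\|N}i_m\ge\frac{zH}{12}.
\end{equation}

Let $T$ be the amplifier of Proposition~\ref{prop:amplifier}, and put
\[
D=TZ,\qquad D'=\sum_{m\|N}\frac1{g_m}\,TR_m .
\]
By Proposition~\ref{prop:translate}(3) and \eqref{eq:many}, $I(D,D')\ge zH/12$. By \eqref{eq:degT}, \eqref{eq:isog-height} and Lemma~\ref{lemma:qm},
\[
\deg D\ll zM,\qquad h^+(D)\ll zMH,\qquad \deg D'\le h^+(D')\le MN^{1/2+o(1)}.
\]
In particular $h^+(D)h^+(D')/\mu=o(zH)$.

By Lemma~\ref{lemma:distinct}, a point can be written as $P/A$ with $P\in Z$ in at most $[K:\Q]$ ways. Hence
\[
\sum_QD(Q)^2\le[K:\Q]\,z\sum_ac(a)^2\psi(a)=[K:\Q]\,z .
\]
With \eqref{eq:same-height} and \eqref{eq:large-disc}, this gives $\En(D)\le[K:\Q](\kappa+o(1))\,zH$.

The points of $TR_m$ have CM by $\Q(\sqrt{-m})$, and at most two values of $m$ give the same field. So each point lies in the support of at most two summands of $D'$. Propositions~\ref{prop:translate}(2), \ref{prop:amplifier} and~\ref{prop:lower} give, in this order,
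\[
\En(D')\ll\sum_{m\|N}\frac{q_m}{g_m}+M^2N^{o(1)}\ll\Pi\sqrt N\ll zH .
\]

Proposition~\ref{prop:hodge} now reads
\[
\frac{zH}{12}\le\bigl(C_1\sqrt\kappa+o(1)\bigr)zH,
\]
where $C_1$ depends only on $K$. If $\kappa$ is chosen with $C_1\sqrt\kappa\le\frac1{24}$, this is impossible for $N$ large.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:plus} and~\ref{thm:star}]
Suppose first that $N\ge N_0$ is admissible and that $x\in X_0^*(N)(K)$ is exceptional. Take $P_0$, $F$ and $\lambda$ as in Theorem~\ref{thm:main}. Conjecture~\ref{conj:abc} with $\varepsilon=\kappa$ gives
\[
\kappa^2N^{1/3}\le\kappa^2h(\lambda)\le B(\kappa,D')
\]
for any $D'\ge[F:\Q]$.

All points of $X_0(N)$ above $x$ have the same field of definition, because $W$ acts over $\Q$. So in Theorem~\ref{thm:plus} we may take $D'=6D$, and the right hand side is a constant. In Theorem~\ref{thm:star} we take $D'=6\cdot2^{\omega(N)}[K:\Q]$, and the right hand side is $N^{o(1)}$. In both cases $N$ is bounded, say by $N_1\ge N_0$.

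Now let $N$ be arbitrary. If $\ell$ is a prime with $\ell^2\mid N$, consider the map
\[
X_0(N)\to X_0(N/\ell^2),\qquad(E,C)\mapsto\bigl(E/C[\ell],\,C[N/\ell]/C[\ell]\bigr).
\]
It is defined over $\Q$, preserves isogeny classes, and induces a map $X_0^*(N)\to X_0^*(N/\ell^2)$ (see \cite{ElkiesK} and \cite[\S2]{HKL}). So it sends exceptional $K$-points to exceptional $K$-points, and it does not increase the degree of their lifts.

Given a prime power $p^e\,\|\,N$, apply these maps at all primes other than $p$ until the level is admissible. The resulting level is divisible by $p^e$, so $p^e\le N_1$. As this holds for every $p\mid N$, the level $N$ is bounded.

Finally, a point of $X_0^+(N)(K)$ maps to $X_0^*(N)(K)$ and lifts to a point of $X_0(N)$ of degree at most $2[K:\Q]$. This gives the last assertion of Theorem~\ref{thm:plus}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADK} N.~Ad\v{z}aga, M.~Derickx and T.~Keller. Semi-stable models, local heights and quadratic Chabauty for $X_0(N)^*$. arXiv:2609.40207.

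\bibitem{AHS} E.~Assaf, S.~Hashimoto and A.~Shnidman. Exceptional points on Atkin--Lehner quotients. arXiv:2609.00516.

\bibitem{BP} Yu.~Bilu and P.~Parent. Serre's uniformity problem in the split Cartan case. \emph{Ann. of Math.} 173 (2011), 569--584.

\bibitem{BPR} Yu.~Bilu, P.~Parent and M.~Rebolledo. Rational points on $X_0^+(p^r)$. \emph{Ann. Inst. Fourier} 63 (2013), 957--984.

\bibitem{Bombieri} E.~Bombieri. \emph{Le grand crible dans la th\'eorie analytique des nombres}. Ast\'erisque 18, 1974.

\bibitem{Bost} J.-B.~Bost. Potential theory and Lefschetz theorems for arithmetic surfaces. \emph{Ann. Sci. \'Ecole Norm. Sup.} 32 (1999), 241--312.

\bibitem{ElkiesABC} N.~D.~Elkies. $ABC$ implies Mordell. \emph{Internat. Math. Res. Notices} (1991), no.~7, 99--109.

\bibitem{ElkiesK} N.~D.~Elkies. On elliptic $K$-curves. In \emph{Modular curves and abelian varieties}, Progr. Math. 224, 81--91. Birkh\"auser, 2004.

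\bibitem{Faltings} G.~Faltings. Calculus on arithmetic surfaces. \emph{Ann. of Math.} 119 (1984), 387--424.

\bibitem{Galbraith} S.~D.~Galbraith. Rational points on $X_0^+(p)$. \emph{Experiment. Math.} 8 (1999), 311--318.

\bibitem{GR} \'E.~Gaudron and G.~R\'emond. Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies. \emph{Comment. Math. Helv.} 89 (2014), 343--403.

\bibitem{GS} A.~Granville and H.~M.~Stark. $ABC$ implies no ``Siegel zeros'' for $L$-functions of characters with negative discriminant. \emph{Invent. Math.} 139 (2000), 509--523.

\bibitem{HKL} S.~Hashimoto, T.~Keller and S.~Le Fourn. Rational points on $X_0(N)^*$ when $N$ is non-squarefree. arXiv:2505.00680.

\bibitem{Hriljac} P.~Hriljac. Heights and Arakelov's intersection theory. \emph{Amer. J. Math.} 107 (1985), 23--38.

\bibitem{Lang} S.~Lang. \emph{Elliptic functions}. Second edition, Springer, 1987.

\bibitem{Mumford} D.~Mumford. A remark on Mordell's conjecture. \emph{Amer. J. Math.} 87 (1965), 1007--1016.

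\bibitem{Parent} P.~Parent. Heights on squares of modular curves. With an appendix by P.~Autissier. arXiv:1606.09553.

\bibitem{Silverman} J.~H.~Silverman. Heights and elliptic curves. In \emph{Arithmetic geometry}, 253--265. Springer, 1986.

\bibitem{Sound} K.~Soundararajan. Extreme values of zeta and $L$-functions. \emph{Math. Ann.} 342 (2008), 467--486.

\bibitem{Vojta} P.~Vojta. A more general $abc$ conjecture. \emph{Internat. Math. Res. Notices} (1998), no.~21, 1103--1116.

\bibitem{Curvature} \emph{A curvature proof of Vojta's geometric height inequality}. Preprint, arXiv:2612.33126.

\bibitem{Tensor} \emph{Arithmetic tensor geometry and the cost of sharing information}. Preprint, arXiv:2612.21913.

\end{thebibliography}

\end{document}
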